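\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\Bignorm}[1]{\Bigl\lVert#1\Bigr\rVert}
\newcommand{\sn}[1]{\lvert\!\lvert\!\lvert#1\rvert\!\rvert\!\rvert}
\newcommand{\term}[1]{{\textit{\textbf{#1}}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\N}{\mathbb N}
\newcommand{\Kp}{\mathcal K_p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fw}{\mathfrak w}
\newcommand{\sI}{\sigma_{\mathrm I}}
\newcommand{\Split}{\mathsf{split}}
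\newcommand{\Fill}{\mathsf{fill}}
\newcommand{\Skip}{\mathsf{skip}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}

\begin{document}

\title{Tsirelson's original space has bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  R.~C. James showed in~\cite{James} that $c_0$ and $\ell_1$ cannot be
  distorted. It is a long-standing question whether a Banach space which can
  be distorted can always be distorted arbitrarily much. We answer it in the
  negative: every infinite dimensional subspace of Tsirelson's original space
  $T^*$ has distortion constant between $2$ and $4$. For the same space built
  with a parameter $0<\theta<1$ the constant lies between $\theta^{-1}$ and
  $\theta^{-2}$, so there are distortable spaces with distortion constant
  arbitrarily close to~$1$. As an application, we show that two classical
  measures of strict singularity are equivalent for operators defined on
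  these spaces.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with a question which goes back to the theorem of
R.C.~James~\cite{James} that $c_0$ and $\ell_1$ are not distortable. All our
spaces are real, and a subspace is always closed and infinite dimensional.
The \term{distortion constant} of a Banach space $(X,\norm{\cdot})$ is
$$
 d(X)=\sup_{\sn{\cdot}}\ \inf_{Z}\ \sup\Bigl\{\frac{\sn{x}}{\sn{y}}\Bigm|
 x,y\in Z,\ \norm{x}=\norm{y}=1\Bigr\},
$$
where $\sn{\cdot}$ runs over the equivalent norms on $X$ and $Z$ over the
subspaces of~$X$. The space is \term{distortable} if $d(X)>1$ and
\term{arbitrarily distortable} if $d(X)=\infty$. It has \term{bounded
distortion} if $d(Y)$ is bounded over all subspaces $Y$ of~$X$.

V.D.~Milman~\cite{Milman} proved that a space containing neither $c_0$ nor
any $\ell_p$ has a distortable subspace, and B.S.~Tsirelson~\cite{Ts}
constructed the first such space. Th.~Schlumprecht~\cite{Sch} found the first
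arbitrarily distortable space, and E.~Odell and Schlumprecht~\cite{OS} proved
that $\ell_p$ is arbitrarily distortable for $1<p<\infty$. These results left
open whether $1<d(X)<\infty$ is possible, and in particular whether there is
a distortable space of bounded distortion; see the survey~\cite{OS2}. Such a
space has to be rather special. It contains an asymptotic $\ell_p$ or
asymptotic $c_0$ subspace by Milman and N.~Tomczak-Jaegermann~\cite{MT}, an
unconditional basic sequence by Tomczak-Jaegermann~\cite{TJ}, and hence the
spaces $\ell_1^n$ uniformly by B.~Maurey~\cite{Maurey}. Most attention has
gone to the space $T$ of T.~Figiel and W.B.~Johnson~\cite{FJ}, whose dual
$T^*$ is Tsirelson's original space. It is known that $d(T)\ge2$, and that
certain natural families of norms do not distort $T$
arbitrarily~\cite{OTW,OT}. As far as we know, no space with $1<d(X)<\infty$
has been found before.

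Our starting point is the paper of G.~Androulakis, P.~Dodos, G.~Sirotkin and
V.G.~Troitsky~\cite{ADST}. They grade a strictly singular operator $S$ by
asking how soon, in terms of Schreier families, the span of every basic
sequence meets the set $\{x\ne0\mid\norm{Sx}\le\alpha\norm{x}\}$. Their
results on operators on hereditarily indecomposable spaces use the principle
\cite[Proposition~2.c.4]{LT} that if these sets meet every subspace for
\emph{all} $\alpha>0$, then $S$ is small on a whole subspace. Suppose that we
have this information for \emph{one} value of~$\alpha$. Is there a subspace
on which $S$ has norm at most $C\alpha$, with $C$ depending only on the
domain? This is the bounded distortion problem in the language of operators.
The answer is negative for Hilbert space by~\cite{OS}, and for every
hereditarily indecomposable space by~\cite{TJ}.

Our main result, Theorem~\ref{main}, gives a positive answer for the duals
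$X_\theta$ of the Tsirelson spaces $T_\theta$, $0<\theta<1$, with any
$C>\theta^{-2}$. It follows (Theorem~\ref{dist}) that
$$
  \theta^{-1}\le d(Y)\le\theta^{-2}\qquad\text{for every subspace $Y$ of }X_\theta.
$$
In particular $T^*=X_{1/2}$ is a distortable space of bounded distortion.
Applications to strictly singular operators, to renormings and to quotients
of $T_\theta$ are given in Section~\ref{appl}. We do not decide whether
$T_\theta$ itself is arbitrarily distortable.

The proof uses a game in which one player builds a vector of small seminorm
along a finite tree, while his opponent dictates the branching of the tree
and the vectors put at its ends. Since $X_\theta$ is asymptotically $c_0$, the
opponent's replies to all possible histories can be packed into a single block
sequence, and this shows that the builder has a winning strategy. We then
construct a subspace whose vectors are so deep and so sparse that the
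strategy can be made to reproduce them, up to errors which a given functional
hardly sees. Games were brought into this subject by
W.T.~Gowers~\cite{Gowers} and by Maurey, Milman and
Tomczak-Jaegermann~\cite{MMT}. The estimates of Section~\ref{blocks} are
versions of known ones: James's blocking argument~\cite{James}, the rapidly
increasing sequences of \cite{Sch,GM}, which also underlie the known
distortion of $T$, and the comparison of block sequences due to P.G.~Casazza,
Johnson and L.~Tzafriri~\cite{CJT}. We prove them in the form that we need.

We now fix notation and recall the spaces. For $x\in c_{00}$ let $\ran x$ be
the smallest interval containing $\supp x$, and for $E\subseteq\N$ let $Ex$
be the restriction of $x$ to~$E$. For finite sets we write $E<F$ if
$\max E<\min F$, and for vectors $x<y$ means $\supp x<\supp y$. An integer
$k$ is identified with $\{k\}$ in this notation, and if $k<x$ we say that $x$
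lies \term{beyond}~$k$. Fix $0<\theta<1$. The space $T_\theta$ is the
completion of $c_{00}$ under the norm satisfying
$$
 \norm{g}_*=\max\Bigl\{\norm{g}_\infty,\
 \sup\theta\sum_{i=1}^k\norm{E_ig}_*\Bigr\},
$$
where the supremum is over all $k$ and all intervals $k\le E_1<\dots<E_k$.
Its dual is $(X_\theta,\norm{\cdot})$, and we regard the elements of
$T_\theta$ as functionals on~$X_\theta$. For $k\in\N$ and $g\in c_{00}$ put
$$
 \norm{g}_{[k]}=\max\Bigl\{\sum_{i=1}^k\norm{E_ig}_*\Bigm|
 E_1<\dots<E_k\text{ intervals}\Bigr\}.
$$
These norms increase with $k$, and
$\norm{g}_*\le\norm{g}_{[k]}\le k\norm{g}_*$.

\begin{remark}\label{basic}
We will use the following standard facts.
\begin{enumerate}
\item\label{b-refl} The spaces $T_\theta$ and $X_\theta$ are reflexive, and
  the unit vectors $(e_i)$ form a normalized $1$-unconditional basis in each.
\item\label{b-norming} Let $\mathcal N$ be the smallest set which contains all
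  $\pm e_i$ and contains $\theta(u_1+\dots+u_k)$ whenever
  $k\le u_1<\dots<u_k$ belong to it. Then $\mathcal N$ is closed under
  non-zero restrictions and $\norm{g}_*=\sup_{u\in\mathcal N}g(u)$.
\item\label{b-c0} If $k\le x_1<\dots<x_k$ then
  $\norm{x_1+\dots+x_k}\le\theta^{-1}\max_i\norm{x_i}$.
\item\label{b-l1} If $k\le g$ then $\norm{g}_{[k]}\le\theta^{-1}\norm{g}_*$.
\end{enumerate}
\end{remark}

For \eqref{b-refl} and \eqref{b-norming} see \cite{FJ,CS}. The other two are
immediate from the definition.

\section{Block sequences in $X_\theta$ and $T_\theta$}\label{blocks}

In this section and the next, $Y$ is a subspace of $X_\theta$ spanned by a
normalized block sequence, and $Y_0=Y\cap c_{00}$.

\begin{definition}
  Let $k\in\N$. We call $(x,g)\in Y_0\times c_{00}$ a \term{$k$-pair} if
  $$
   k<x,\quad \supp g\subseteq\ran x,\quad \norm{x}\le1,\quad g(x)=1,\quad
   \norm{g}_{[k]}\le1+\tfrac1k .
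  $$
\end{definition}

\begin{lemma}\label{pairs}
  For every $k$ there exists a $k$-pair.
\end{lemma}

\begin{proof}
  Choose $N\in\N$ and $\delta>0$ with $(1+\delta)(1+k/N)\le1+1/k$, and then
  $r$ with $(1+\delta)^r>\theta^{-1}$. Take $N^r$ successive unit vectors of
  $Y_0$ beyond $\max\{k,N^r\}$. Add them in consecutive groups of $N$, add the
  resulting vectors in consecutive groups of $N$, and so on, $r$ times. One of
  the sums $s=s_1+\dots+s_N$ so formed satisfies
  $\norm{s}\le(1+\delta)\min_i\norm{s_i}$. Otherwise the last sum would have
  norm at least $(1+\delta)^r$, contrary to Remark~\ref{basic}\eqref{b-c0}.

  Choose $g_i$ supported in $\ran s_i$ with $g_i(s_i)=\norm{s}$ and
  $\norm{g_i}_*\le1+\delta$. Put $x=s/\norm{s}$ and $g=\frac1N\sum_ig_i$. If
  $E_1<\dots<E_k$ are intervals, then $E_l$ meets $\ran s_i$ for at most $N+k$
  pairs $(l,i)$. Hence $\norm{g}_{[k]}\le(1+\delta)(1+k/N)$, and $(x,g)$ is a
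  $k$-pair.
\end{proof}

\begin{lemma}\label{ris}
  Let $(x_l,g_l)$ be a $k_l$-pair for $l=1,\dots,N$, where
  $k_{l+1}\ge\max\supp x_l$.
  \begin{enumerate}
  \item\label{ris-a} If $J\subseteq\{1,\dots,N\}$ then
    $\norm{\sum_{l\in J}g_l}_*\le(1+1/k_1)(1+\theta\,\#J)$.
  \item\label{ris-b} If $N\ge3k^2(k+2)/\theta$ and $k_1>\max\{k,N\}$, then
    $x=\theta\sum_lx_l$ and $g=\frac1{\theta N}\sum_lg_l$ form a $k$-pair.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Put $A=1+1/k_1$, so that $\norm{g_l}_{[k_l]}\le A$ for all $l$.

  \eqref{ris-a} The supremum norm of the sum is at most $A$. Let
  $m\le E_1<\dots<E_m$ be intervals, and let $l_0$ be the first $l\in J$ with
  $\max\supp x_l\ge\min E_1$; if there is none, there is nothing to estimate.
  The intervals miss $\supp g_l$ for $l\in J$, $l<l_0$. We have
  $\theta\sum_i\norm{E_ig_{l_0}}_*\le\norm{g_{l_0}}_*\le A$. For $l>l_0$ we
  have $m\le k_l$, so $\theta\sum_i\norm{E_ig_l}_*\le\theta A$. Adding these
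  estimates gives the result.

  \eqref{ris-b} Clearly $g(x)=1$, and $\norm{x}\le1$ by
  Remark~\ref{basic}\eqref{b-c0}. Let $E_1<\dots<E_k$ be intervals and
  $J_i=\{l\mid\ran x_l\subseteq E_i\}$. Each $E_i$ meets $\ran x_l$ for at
  most two values $l\notin J_i$. By \eqref{ris-a},
  $$
   \sum_{i=1}^k\norm{E_ig}_*\le\frac{A(\theta N+3k)}{\theta N}
   \le\Bigl(1+\frac1{k+1}\Bigr)\Bigl(1+\frac1{k(k+2)}\Bigr)=1+\frac1k.
   \qedhere
  $$
\end{proof}

Let $p=(p_n)_{n\ge0}$ be a strictly increasing sequence in $\N$. Denote by
$\Kp$ the smallest subset of $c_{00}$ which contains $e_n$ for all $n\ge1$,
and contains $\theta(\varphi_1+\dots+\varphi_k)$ whenever
$\varphi_1<\dots<\varphi_k$ belong to it and $k\le2p_{n-1}$ for
$n=\min\supp\varphi_1$. This set is closed under non-zero restrictions.

\begin{lemma}\label{upper}
  Let $g_n$ be supported in $(p_{n-1},p_n]$ for $n\ge1$, with only finitely
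  many $g_n$ non-zero. Then
  $$
   \Bignorm{\sum_ng_n}_*\le\theta^{-1}\sup_{\varphi\in\Kp}
   \sum_n\varphi(n)\norm{g_n}_{[p_{n-1}]}.
  $$
\end{lemma}

\begin{proof}
  Put $A_n=\norm{g_n}_{[p_{n-1}]}$. It is enough to estimate $\sum_ng_n(u)$
  for $u\in\mathcal N$ lying beyond $p_0$. For such $u$ let $\nu(u)$ be the
  index $n$ with $\min\supp u\in(p_{n-1},p_n]$.

  \textit{Claim:} There is $\varphi\in\Kp\cup\{0\}$, supported beyond
  $\nu(u)$, such that $\abs{g_n(u)}\le\varphi(n)A_n$ for all $n>\nu(u)$.

  We use induction on the construction of $u$. For $u=\pm e_i$ take
  $\varphi=0$. Let $u=\theta(u_1+\dots+u_k)$ with $k\le u_1<\dots<u_k$. Put
  $\nu_i=\nu(u_i)$ and $\nu_{k+1}=\infty$, and let $\varphi_i$ correspond
  to~$u_i$. Note that $k\le p_{\nu_1}$. Thus for every $n>\nu_1$,
  $$
    \abs{g_n(u)}\le\theta\sum_i\norm{(\ran u_i)g_n}_*\le\theta A_n.
  $$
  If $\nu_i<n<\nu_{i+1}$, then $u_i$ is the only summand whose support can
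  meet $(p_{n-1},p_n]$, and so $\abs{g_n(u)}\le\theta\varphi_i(n)A_n$. Let
  $\varphi$ be $\theta$ times the sum of the vectors $e_n$,
  $n\in\{\nu_2,\dots,\nu_k\}\setminus\{\nu_1\}$, and of the restrictions of
  $\varphi_i$ to $(\nu_i,\nu_{i+1})$, $i\le k$. The non-zero summands are
  successive when suitably ordered, they lie beyond $\nu_1$, and there are at
  most $2k\le2p_{\nu_1}$ of them. Hence $\varphi\in\Kp\cup\{0\}$, and the
  claim follows.

  Finally, $\psi=\theta(e_{\nu(u)}+\varphi)$ belongs to $\Kp$, and
  $\abs{g_n(u)}\le\theta^{-1}\psi(n)A_n$ for all $n$.
\end{proof}

The following consequence will allow us to hide error terms from a given
functional.

\begin{corollary}\label{windows}
  Let $K\in\N$ and $f\in T_\theta$. For $m=1,\dots,r$ let
  $W_m^1<\dots<W_m^K$ be finite intervals. Put $p_0=K$ and $p_m=\max W_m^K$,
  and suppose that $2p_{m-1}<W_m^1$. For each $m$ let $W_m$ be one of the
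  intervals $W_m^i$ for which $\norm{W_m^if}_*$ is least. Then
  $$
    \Bignorm{\sum_{m=1}^rW_mf}_*\le\frac{\norm{f}_*}{\theta^3K}.
  $$
\end{corollary}

\begin{proof}
  Let $I_m=(2p_{m-1},p_m]$. Using Remark~\ref{basic}\eqref{b-l1} twice, we get
  $$
   \norm{W_mf}_{[p_{m-1}]}\le\frac{\norm{W_mf}_*}{\theta}
   \le\frac{\norm{I_mf}_{[K]}}{\theta K}\le\frac{\norm{I_mf}_*}{\theta^2K}.
  $$
  Choose $x_m$ supported in $I_m$ with $\norm{x_m}\le1$ and
  $f(x_m)=\norm{I_mf}_*$. Extend $(p_m)$ to an infinite sequence $p$. By
  Remark~\ref{basic}\eqref{b-c0} and induction,
  $\norm{\sum_{m\le r}\varphi(m)x_m}\le1$ for all $\varphi\in\Kp$. Therefore
  $\sum_{m\le r}\varphi(m)\norm{I_mf}_*\le\norm{f}_*$, and Lemma~\ref{upper}
  applies.
\end{proof}

\section{A game associated with a seminorm}\label{game}

Let $\sn{\cdot}$ be a seminorm on $Y$, and let $M\ge1$ satisfy
$\sn{x}\le M\norm{x}$ on $Y$. We assume that
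\begin{equation}\label{H}
  \parbox{0.8\textwidth}{the linear span of every infinite block sequence in
  $Y_0$ contains a vector $x\ne0$ with $\sn{x}\le\norm{x}$.}
\end{equation}
Fix $0<\gamma<1$ and $K\in\N$.

In the game below, two players grow an ordered rooted tree and \term{enter}
certain vectors. Some nodes are \term{pending}, and the leftmost pending node
is called \term{current}. At the start the tree consists of its root, which
is pending and has depth~$0$. An \term{offer} is a triple $(W,h,\iota)$,
where the \term{window} $W$ is a non-empty finite interval, $h\in Y_0$ is
supported in $W$, and $\iota\in\{\Split,\Fill\}$. The \term{reach} of a
position is the largest of $K$ and of the integers in all the windows and
supports played so far.

\begin{definition}\label{D:game}
  Suppose that the current node has depth $d$. A round consists of the
  following moves.
  \begin{enumerate}
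  \item Player I names a number $N\in\N$.
  \item Player II presents $K$ offers $(W^i,h^i,\iota^i)$, where
    $W^1<\dots<W^K$ lie beyond twice the reach.
  \item Player I accepts one of the offers, and its vector $h^i$ is entered.
    If $\iota^i=\Split$, the current node receives $N$ children, which become
    pending. If $\iota^i=\Fill$, Player I plays non-zero vectors
    $x_1<\dots<x_N$ from $Y_0$, of norm at most $1$ and lying beyond $W^K$,
    and the vector
    $$\gamma\theta^{d+2}(x_1+\dots+x_N)$$
    is entered. In both cases the current node ceases to be pending.
  \end{enumerate}
  When no pending node is left, there is one \term{last round}. In it,
  Player~I names a number, Player~II presents $K$ offers as above, and
  Player~I accepts one, whose vector is entered; the play then ends.
  Player~II wins if the play ends and the sum $z$ of all entered vectors
  satisfies $\norm{z}\le1$ and $\sn{z}\le1$. Otherwise Player~I wins.
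\end{definition}

\begin{proposition}\label{wins}
  Player II has a winning strategy.
\end{proposition}

\begin{proof}
  Player II can only win after finitely many moves, so the game is determined
  by the Gale--Stewart theorem~\cite{GS}. It therefore suffices to defeat an
  arbitrary strategy $\sI$ of Player~I. In this proof a position means a
  finite play $\pi$, consistent with $\sI$, which ends with Player~I naming a
  number $N(\pi)$. Let $s(\pi)$ be the sum of the vectors entered in~$\pi$.
  Call an offer \emph{acceptable} at $\pi$ if it is part of some legal move of
  Player~II in reply to which $\sI$ accepts it.

  \textit{Claim~1:} For every position $\pi$ there is $k(\pi)\in\N$ such that
  every offer whose window lies beyond $k(\pi)$ is acceptable at $\pi$.

  Otherwise there are unacceptable offers with windows arbitrarily far out.
  Then Player~II has a legal move made up of $K$ of them, and $\sI$ must
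  accept one. This proves Claim~1.

  For $n\in\N$ let $G_n$ be a finite $\delta_n$-net in
  $[-\theta^{-1},\theta^{-1}]$ containing $0$, where
  $\delta_n=2^{-n}(1-\gamma)/(4M)$. A \emph{record} of length $n\ge0$ is a
  sequence $\rho=(b_m,\iota_m)_{m=1}^n$ with $b_m\in G_m$ and
  $\iota_m\in\{\Skip,\Split,\Fill\}$. There are finitely many records of each
  length. We will construct a block sequence $(v_n)$ in $Y_0$ with
  $\theta\le\norm{v_n}\le1$, declare some records \emph{live}, and attach to
  each live record $\rho$ a position $\pi(\rho)$, in such a way that
  \begin{equation}\label{inv}
    \sum_{m=1}^nb_mv_m-s\bigl(\pi(\rho)\bigr)\quad
    \text{is supported beyond }k\bigl(\pi(\rho)\bigr).
  \end{equation}
  The empty record is live, and its position consists of the first move
  of~$\sI$.

  Suppose that $v_1,\dots,v_{n-1}$ and the positions for records of length
  less than $n$ have been chosen. Let $R$ be the number of records of
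  length~$n$. Take an integer $q$ beyond the supports of $v_1,\dots,v_{n-1}$
  such that
  \begin{equation}\label{q}
    q>k(\pi),\qquad q>2N(\pi)+2,\qquad q>1+RN(\pi)
  \end{equation}
  for all positions $\pi$ attached so far. We build $v_n$ by adding successive
  pieces to a vector $v$, increasing $q$ as we go. To begin, take a unit
  vector $y\in Y_0$ beyond $q$, put $v=\theta y$, and increase $q$ to
  $\max\supp v$.

  Now go through the records $\rho=(b_m,\iota_m)_{m=1}^n$ whose initial
  segment $\rho'$ of length $n-1$ is live, one at a time. Write
  $\pi'=\pi(\rho')$. If $\iota_n=\Skip$, then $\rho$ is live and
  $\pi(\rho)=\pi'$. If $\iota_n\ne\Skip$, then $\rho$ is declared live
  precisely when $\pi'$ has a current node, say of depth $d$, and either
  $\iota_n=\Split$ or $\abs{b_n}>\gamma\theta^{d+1}$. In this case put
  $$
    W=\bigl(k(\pi'),q\bigr],\qquad h=\sum_{m<n}b_mv_m+b_nv-s(\pi').
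  $$
  By \eqref{inv} for $\rho'$ and by \eqref{q}, $h$ is supported in $W$. By
  Claim~1, Player~II has a move in reply to which $\sI$ accepts
  $(W,h,\iota_n)$. Let him make this move, and let $\pi(\rho)$ be the position
  reached when $\sI$ has completed the round and named its next number. If
  $\iota_n=\Fill$, then in this round $\sI$ has played vectors
  $x_1<\dots<x_{N(\pi')}$ beyond $q$, and we add to $v$ the piece
  $$
    \theta\sum_{i=1}^{N(\pi')}\frac{\gamma\theta^{d+1}}{b_n}\,x_i.
  $$
  In both cases $s(\pi(\rho))=\sum_{m<n}b_mv_m+b_nv$ for the present value
  of~$v$. Before turning to the next record, increase $q$ so that it exceeds
  $\max\supp v$ and $k(\pi(\rho))$.

  Let $v_n$ be the final value of $v$. All pieces added after $\pi(\rho)$ was
  first attached lie beyond $k(\pi(\rho))$, so \eqref{inv} holds. The vector
  $v_n$ is $\theta$ times a sum of successive vectors of norm at most $1$, one
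  of which is $y$. By \eqref{q} their number is less than $\min\supp v_n$.
  Hence $\theta\le\norm{v_n}\le1$, and the construction is complete.

  By \eqref{H} there is $x=\sum_{n=1}^ra_nv_n$ with
  $\sn{x}\le\norm{x}=(1+\gamma)/2$. Since $\abs{a_n}\le\theta^{-1}$, we can
  choose $b_n\in G_n$ with $\abs{a_n-b_n}\le\delta_n$. Then
  $z=\sum_{n=1}^rb_nv_n$ satisfies
  \begin{equation}\label{z}
    \gamma<\norm{z}\le1,\qquad\sn{z}\le1.
  \end{equation}
  From now on we only consider records with these coefficients $b_n$. For an
  interval $I\subseteq\{1,\dots,r\}$ put $z_I=\sum_{n\in I}b_nv_n$, and call
  $I$ \emph{$d$-large} if $\norm{z_I}>\gamma\theta^d$.

  \textit{Claim~2:} Let $I$ be $d$-large, and let $\rho$ be a live record of
  length $\min I-1$ such that the current node $u$ of $\pi(\rho)$ has
  depth~$d$. Then $\rho$ extends to a live record of length $\max I$, whose
  position is obtained from $\pi(\rho)$ by playing the rounds for $u$ and all
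  its descendants, and no other rounds.

  We use induction on $\#I$. If $\abs{b_n}>\gamma\theta^{d+1}$ for some
  $n\in I$, put $\Fill$ at this index and $\Skip$ at the other indices of $I$.
  Otherwise $\norm{b_nv_n}\le\gamma\theta^{d+1}$ for all $n\in I$. Let $J_1$
  be the shortest $(d+1)$-large initial segment of $I$, let $J_2$ be the
  shortest $(d+1)$-large initial segment of $I\setminus J_1$, and continue as
  long as possible, obtaining $J_1,\dots,J_m$ with $m\ge0$. Separating the
  last index from each $J_l$, we write $z_I$ as a sum of at most $2m+1$
  successive vectors of norm at most $\gamma\theta^{d+1}$. Since $I$ is
  $d$-large, Remark~\ref{basic}\eqref{b-c0} and \eqref{q} give
  $$
    2m+1>\min\supp v_{\min I}>2N+2,\qquad\text{where }N=N(\pi(\rho)).
  $$
  Thus $m\ge N+1$. Put $\Split$ at $\min I$, so that $u$ receives $N$ children
  of depth $d+1$. The intervals $J_2,\dots,J_{N+1}$ do not contain $\min I$.
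  Apply the induction hypothesis to them in turn, one for each child, and put
  $\Skip$ at the remaining indices of $I$. This proves Claim~2.

  By \eqref{z}, Claim~2 applies to $I=\{1,\dots,r\}$, $d=0$ and the empty
  record. We obtain a live record of length $r$ whose position $\pi$ is in the
  last round. By \eqref{inv} and Claim~1, Player~II can make $\sI$ accept an
  offer with vector $z-s(\pi)$. The play ends with sum $z$, and Player~II wins
  by \eqref{z}.
\end{proof}

\section{Bounded distortion}

\begin{theorem}\label{main}
  Let $Y$ be a subspace of $X_\theta$, let $\sn{\cdot}$ be a continuous
  seminorm on $Y$, and let $\alpha>0$. Suppose that every subspace of $Y$
  contains a vector $x\ne0$ with $\sn{x}\le\alpha\norm{x}$. Then for every
  $\varepsilon>0$ there is a subspace $Z$ of $Y$ such that
  $$
   \sn{x}\le(\theta^{-2}+\varepsilon)\,\alpha\norm{x}\qquad\text{for all }x\in Z.
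  $$
\end{theorem}

For every $\delta>0$, the space $Y$ has a subspace which is
$(1+\delta)$-isomorphic to a block subspace of $X_\theta$. Transfer the
seminorm to this block subspace and divide it by a number slightly greater
than $\alpha$. By the density of the finitely supported vectors, we are then
in the situation of Section~\ref{game}, with \eqref{H} satisfied, and it
suffices to find a subspace on which
$\sn{x}\le(\theta^{-2}+\varepsilon)\norm{x}$.

We keep the notation of that section and fix a winning strategy $\sigma$ of
Player~II. From now on a \term{position} is a finite play consistent with
$\sigma$ which ends at the beginning of a round. It is \term{active} if it
has a current node.

By a \term{vector tree} $\ft$ we mean a finite ordered rooted tree with a
non-zero vector $x_u\in Y_0$ of norm at most $1$ at each node $u$, such that
whenever $u$ has children $u_1,\dots,u_N$, $N\ge1$, we have
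$$
  x_{u_1}<\dots<x_{u_N}\qquad\text{and}\qquad
  x_u=\theta(x_{u_1}+\dots+x_{u_N}).
$$
The vector at the root is denoted by $x(\ft)$. Changing the signs of all the
vectors gives a vector tree $-\ft$.

\begin{definition}
  Let $\pi$ be an active position, and identify its current node with the root
  of a vector tree $\ft$. Player~I \term{follows} $\ft$ from $\pi$ if he plays
  against $\sigma$ in this way. When a node $u$ of $\ft$ with children
  $u_1,\dots,u_N$ is current, he names $N$ and accepts any one of the offers.
  In case of $\Fill$ he plays $x_{u_1},\dots,x_{u_N}$. In case of $\Split$ the
  new nodes are identified with $u_1,\dots,u_N$. He stops when no node of
  $\ft$ is pending.

  We say that $\ft$ \term{fits} $\pi$ if, whichever offers are accepted, no
  terminal node of $\ft$ becomes current and all the moves just described are
  legal. In this case $\pi[\ft]$ denotes the finite set of positions at which
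  he can stop.
\end{definition}

The only way in which such a move can be illegal is that, in case of $\Fill$,
the vector $x_u$ fails to lie beyond the windows just presented.

\begin{lemma}\label{small}
  If $\ft$ fits the initial position, then
  $$
    \sn{x(\ft)}\le C:=\frac1{\gamma\theta}\Bigl(1+\frac M{\theta^3K}\Bigr).
  $$
\end{lemma}

\begin{proof}
  By the Hahn--Banach theorem there is $f\in T_\theta$ with $\norm{f}_*\le M$,
  $f(x(\ft))=\sn{x(\ft)}$ and $\abs{f(y)}\le\sn{y}$ for $y\in Y$. Let
  Player~I follow $\ft$ and then play the last round. In every round let him
  accept an offer whose window $W^i$ makes $\norm{W^if}_*$ least.

  A $\Fill$ at a node $u$ of depth $d$ enters $\gamma\theta\cdot\theta^dx_u$,
  and every branch of $\ft$ contains exactly one node at which a $\Fill$
  occurs. Hence the sum of all entered vectors is $z=\gamma\theta x(\ft)+h$,
  where $h$ is the sum of the vectors of the accepted offers. Let $W$ be the
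  union of the accepted windows. The vectors played by Player~I are supported
  outside $W$, so $h=Wz$. Since $\sigma$ wins, $\norm{z}\le1$ and
  $\sn{z}\le1$. By Corollary~\ref{windows},
  $$
   \gamma\theta\,\sn{x(\ft)}=f(z)-(Wf)(z)\le1+\norm{Wf}_*\le1+\frac M{\theta^3K}.
   \qedhere
  $$
\end{proof}

Next we show that finitely many positions can be fitted simultaneously by a
vector of norm almost~$1$.

\begin{lemma}\label{fit}
  Let $\Pi$ be a finite set of active positions and $k\in\N$. There are a
  vector tree $\ft$ and $g\in c_{00}$ such that $(x(\ft),g)$ is a $k$-pair and
  both $\ft$ and $-\ft$ fit every $\pi\in\Pi$.
\end{lemma}

\begin{proof}
  No play consistent with $\sigma$ is infinite. Hence there is an ordinal
  valued function $o$ on the positions which strictly decreases when a
  position is properly extended. We prove the lemma, for all $k$ at once, by
  induction on $\max_{\pi\in\Pi}(o(\pi)+1)$, understood as $0$ for
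  $\Pi=\varnothing$. In the latter case take a tree with one node and use
  Lemma~\ref{pairs}.

  Let $\Pi\ne\varnothing$ and fix $N\ge3k^2(k+2)/\theta$. At each $\pi\in\Pi$
  let Player~I name $N$, and consider the $K$ offers presented by $\sigma$.
  Choose $k_1>\max\{k,N\}$ beyond all the windows of these offers. Let $\Pi_0$
  be the finite set of positions which result from accepting one of those
  offers that say $\Split$.

  For $l=1,\dots,N$ in turn, apply the induction hypothesis to $\Pi_{l-1}$ and
  $k_l$ to obtain $\ft_l$ and $g_l$, and put
  $$
    \Pi_l=\bigcup_{\pi\in\Pi_{l-1}}\bigl(\pi[\ft_l]\cup\pi[-\ft_l]\bigr),
    \qquad k_{l+1}=\max\supp x(\ft_l).
  $$
  This is legitimate: every position in $\Pi_{l-1}$ properly extends a member
  of $\Pi$, and it is active, its current node being the $l$-th of the $N$
  children just created.

  Let $\ft$ consist of a root carrying $\theta\sum_lx(\ft_l)$, with
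  $\ft_1,\dots,\ft_N$ attached below it, and put
  $g=\frac1{\theta N}\sum_lg_l$. By Lemma~\ref{ris}\eqref{ris-b},
  $(x(\ft),g)$ is a $k$-pair; in particular $\ft$ is a vector tree. Suppose
  that Player~I follows $\ft$ or $-\ft$ from some $\pi\in\Pi$. A $\Fill$ at
  the root is legal because $k_1<x(\ft)$. After a $\Split$ at the root he
  arrives at the $l$-th child in a position from $\Pi_{l-1}$, which
  $\pm\ft_l$ fits. Thus $\pm\ft$ fits $\pi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
  Fix $L,p_0\in\N$. We will choose vector trees $\fw_n$, functionals $g_n$ and
  integers $k_n\ge2p_{n-1}$ such that $w_n=x(\fw_n)$ and $g_n$ form a
  $k_n$-pair, and we will put $p_n=\max\supp w_n$.

  Suppose that these have been chosen for all indices less than $n$. Let $F_n$
  be the finite set consisting of the vectors at the nodes of $\pm\fw_m$,
  $m<n$, and of all vectors
  $$
    \sum_{m<n}c_mw_m\qquad\text{with }c_m\in\{0\}\cup\{\pm\theta^i\mid0\le i\le n+L\}.
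  $$
  Let $H_n$ be $n(n+L+1)$ plus the total number of nodes of
  $\fw_1,\dots,\fw_{n-1}$. Let $\Pi_n$ be the set of active positions in which
  at most $H_n$ rounds have been played, Player~I has named only numbers not
  exceeding $\max\{H_n,2p_{n-1}\}$, and he has played only vectors from $F_n$.
  Since the moves of Player~II are determined by $\sigma$, the set $\Pi_n$ is
  finite. Choose $k_n\ge2p_{n-1}$ beyond all the windows which $\sigma$
  presents when Player~I names a number $N\le2p_{n-1}$ at a position in
  $\Pi_n$. Apply Lemma~\ref{fit} to $\Pi_n$ and $k_n$ to obtain $\fw_n$ and
  $g_n$. This completes the construction.

  Consider a finite ordered rooted tree whose terminal nodes are labelled,
  from left to right, by strictly increasing positive integers. Say that a
  node \emph{begins at} $n$ if the leftmost terminal node below or equal to it
  has label $n$. Call the tree a \emph{scheme} if
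  \begin{enumerate}
  \item[(a)] a node which begins at $n$ has at most $2p_{n-1}$ children, and
  \item[(b)] a terminal node with label $n$ has depth at most $n+L$.
  \end{enumerate}
  Given a scheme, replace its terminal node with label $n$ by $\fw_n$ or
  $-\fw_n$, and put at each of its other nodes $\theta$ times the sum of the
  vectors at the children. Since $2p_{n-1}<w_n$, condition (a) and
  Remark~\ref{basic}\eqref{b-c0} show that the result is a vector tree $\ft$.

  \textit{Claim:} Every such $\ft$ fits the initial position.

  Suppose that Player~I follows $\ft$, that his moves so far have been legal,
  and that a node $u$ of the scheme, beginning at $n$, has just become
  current. The earlier rounds were played at distinct nodes. Each of these is
  either a node of some $\pm\fw_m$ with $m<n$, or a node of the scheme
  beginning at some $m\le n$. By (b) there are at most $n(n+L+1)$ nodes of the
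  second kind. So at most $H_n$ rounds have been played, and all numbers named
  are at most $\max\{H_n,2p_{n-1}\}$. A node at which a $\Fill$ has occurred
  lies entirely to the left of $u$, so the vectors played there belong to
  $F_n$. Therefore the present position is in $\Pi_n$.

  If $u$ is terminal in the scheme, then it is the root of $\pm\fw_n$, which
  fits this position. Otherwise Player~I names a number $N\le2p_{n-1}$, and a
  $\Fill$ is legal because $k_n<x_u$. The claim follows by induction on the
  rounds.

  Let $p=(p_n)_{n\ge0}$ and $\varphi\in\Kp$. By the definition of $\Kp$ there
  is a labelled tree satisfying (a), whose labels form $\supp\varphi$, such
  that $\varphi(n)=\theta^{d_n}$, where $d_n$ is the depth of the terminal
  node with label $n$. Delete the terminal nodes with $d_n>n+L$, together with
  the nodes all of whose terminal descendants have been deleted. What remains
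  is empty or a scheme. By the claim and Lemma~\ref{small}, for every choice
  of signs
  \begin{equation}\label{phi}
    \sn{\textstyle\sum_n\pm\varphi(n)w_n}\le C+M\sum_{n\ge1}\theta^{n+L}
    \le C':=C+\frac{M\theta^L}{1-\theta}.
  \end{equation}

  Now let $x=\sum_{n=1}^ra_nw_n$. Choose a linear functional $f$ on $Y$
  dominated by $\sn{\cdot}$ with $f(x)=\sn{x}$, and put
  $g=\sum_{n=1}^rf(w_n)g_n$. Then $g(x)=f(x)$. By \eqref{phi} we have
  $\sum_n\varphi(n)\abs{f(w_n)}\le C'$ for all $\varphi\in\Kp$. Also $g_n$ is
  supported in $(p_{n-1},p_n]$, and
  $\norm{g_n}_{[p_{n-1}]}\le\norm{g_n}_{[k_n]}\le1+1/p_0$. Lemma~\ref{upper}
  now gives
  $$
   \sn{x}=g(x)\le\norm{g}_*\norm{x}\le
   \frac1\theta\Bigl(1+\frac1{p_0}\Bigr)
   \Bigl[\frac1{\gamma\theta}\Bigl(1+\frac M{\theta^3K}\Bigr)
   +\frac{M\theta^L}{1-\theta}\Bigr]\norm{x}.
  $$
  The parameters $\gamma$, $K$, $L$ and $p_0$ were arbitrary. If $\gamma$ is
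  close to $1$ and the other three are large, the constant is less than
  $\theta^{-2}+\varepsilon$. We take $Z$ to be the closed span of $(w_n)$.
\end{proof}

\begin{theorem}\label{dist}
  Let $0<\theta<1$. Then $\theta^{-1}\le d(Y)\le\theta^{-2}$ for every
  subspace $Y$ of $X_\theta$. In particular, $T^*$ is a distortable space of
  bounded distortion, and $2\le d(T^*)\le4$.
\end{theorem}

\begin{proof}
  Let $\sn{\cdot}$ be an equivalent norm on $Y$ and $0<\varepsilon<1$. Put
  $$
    \alpha=\sup_Z\ \inf\bigl\{\sn{x}\mid x\in Z,\ \norm{x}=1\bigr\},
  $$
  the supremum being over the subspaces of $Y$. Choose $Z_0$ on which
  $\sn{x}\ge(1-\varepsilon)\alpha\norm{x}$. Every subspace of $Z_0$ contains a
  unit vector with $\sn{x}\le(1+\varepsilon)\alpha$. By Theorem~\ref{main},
  $Z_0$ has a subspace on which
  $$
    (1-\varepsilon)\alpha\norm{x}\le\sn{x}\le
    (\theta^{-2}+\varepsilon)(1+\varepsilon)\alpha\norm{x}.
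  $$
  Hence $d(Y)\le\theta^{-2}$.

  For the lower estimate fix $k$, and consider the equivalent norm
  $$
    \sn{x}_k=\sup\bigl\{g(x)\mid g\in c_{00},\ \norm{g}_{[k]}\le1\bigr\}
  $$
  on $X_\theta$. In any block subspace, Lemma~\ref{pairs} gives a vector $x$
  with $\norm{x}\le1$ and $\sn{x}_k\ge(1+1/k)^{-1}$. It also gives
  $k_l$-pairs $(x_l,g_l)$, $l=1,\dots,k$, as in Lemma~\ref{ris}, with $k_1=k$.
  The vector $y=x_1+\dots+x_k$ satisfies $\sn{y}_k\le1$, because
  $g(y)\le\sum_l\norm{(\ran x_l)g}_*\le\norm{g}_{[k]}$ for every $g$. On the
  other hand $(\sum_lg_l)(y)=k$, so Lemma~\ref{ris}\eqref{ris-a} yields
  $\norm{y}\ge k(1+1/k)^{-1}(1+\theta k)^{-1}$. Thus
  $$
    \frac{\sn{x}_k/\norm{x}}{\sn{y}_k/\norm{y}}\ge
    \frac{k}{(1+1/k)^2(1+\theta k)}.
  $$
  Every subspace of $Y$ contains arbitrarily small perturbations of block
  subspaces, so $d(Y)$ is at least the right hand side. Let $k\to\infty$.
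\end{proof}

\section{Applications of Theorem~\ref{main}}\label{appl}

We conclude with several consequences of the preceding results.

\subsection{}
Letting $\theta$ tend to $1$ in Theorem~\ref{dist}, we see that there is no
gap between the non-distortable and the distortable spaces.

\begin{corollary}
  For every $\varepsilon>0$ there is a reflexive Banach space with a
  $1$-unconditional basis, all of whose subspaces $Y$ satisfy
  $1<d(Y)<1+\varepsilon$.
\end{corollary}

\subsection{}
For an operator $S$ defined on a Banach space $Y$,
M.~Schechter~\cite{Schechter} considered the quantities
$$
  \tau(S)=\sup_Z\ \inf_{x\in Z,\ \norm{x}=1}\norm{Sx},\qquad
  \Delta(S)=\sup_Z\ \inf_{Z'\subseteq Z}\norm{S_{|Z'}},
$$
where $Z$ and $Z'$ are subspaces of $Y$. One has $\tau(S)\le\Delta(S)$, and
each of them vanishes exactly when $S$ is strictly singular. If $Y$ is
arbitrarily distortable, then the formal identities from $Y$ to its
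renormings show that no inequality $\Delta(S)\le C\tau(S)$ can hold for all
$S$. For subspaces of $X_\theta$ we obtain the quantitative principle
discussed in the introduction.

\begin{corollary}
  If $S$ is a bounded operator from a subspace of $X_\theta$ into any Banach
  space, then $\tau(S)\le\Delta(S)\le\theta^{-2}\tau(S)$.
\end{corollary}

\begin{proof}
  Let $\alpha>\tau(S)$. Apply Theorem~\ref{main} to the seminorm
  $\sn{x}=\norm{Sx}$ on an arbitrary subspace of the domain.
\end{proof}

\subsection{}
Gowers and Maurey~\cite{GM} showed that a space with a sufficiently good
asymptotic biorthogonal system can be renormed so that all its unconditional
basic sequences have large unconditional constant. By~\cite{OS}, Hilbert
space has such renormings, with the constant as large as we please. This
cannot happen in $X_\theta$.

\begin{corollary}
  For every $\varepsilon>0$ and every equivalent norm on $X_\theta$, each
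  subspace contains a basic sequence which is
  $(\theta^{-2}+\varepsilon)$-unconditional in that norm.
\end{corollary}

\begin{proof}
  By Theorem~\ref{dist}, pass to a further subspace on which the new norm is
  proportional to $\norm{\cdot}$ up to a factor less than
  $\theta^{-2}+\varepsilon$. In it, take a sufficiently small perturbation of
  a block sequence.
\end{proof}

\subsection{}
By duality we obtain a stabilization result for the space of Figiel and
Johnson, with quotients in place of subspaces.

\begin{corollary}
  For every $\varepsilon>0$ and every equivalent norm on $T_\theta$ there is
  an infinite dimensional quotient of $T_\theta$ on which the two quotient
  norms are proportional up to the factor $\theta^{-2}+\varepsilon$.
\end{corollary}

\begin{proof}
  Apply Theorem~\ref{dist} to the dual norm to obtain a subspace $Z$ of
  $X_\theta$. For both norms, $Z$ is isometrically the dual of
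  $T_\theta/Z_\perp$.
\end{proof}

The proof of Proposition~\ref{wins} depends on the fact that any number of
successive vectors can be added far out in $X_\theta$ at a bounded cost. This
fails in $T_\theta$, and the following remains open.

\begin{question}
  Does $T_\theta$ have bounded distortion? What is the exact value of
  $d(X_\theta)$?
\end{question}

\end{document}
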